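# Precedence constrained scheduling on uniformly related machines: an $\tilde O(\sqrt{\log m})$-approximation and a super-constant lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study non-preemptive scheduling of partially ordered jobs on $m$ uniformly related machines, where the goal is to minimize the makespan. The best approximation ratio known for this problem is $O(\log m/\log\log m)$, and whether a constant ratio is possible is one of the ten open problems of Schuurman and Woeginger. We show that, under the Exponential Time Hypothesis, the answer is negative: ratio $o(\log\log m/(\log\log\log m)^2)$ cannot be achieved in polynomial time. A constant ratio is also impossible for the $\ell_p$ norm of the machine completion times, for every $p>1$. On the positive side, we give a randomized algorithm for the makespan with ratio $O(\sqrt{\log m}\,(\log\log m)^3)$. The algorithm rounds a semidefinite relaxation by shifting the jobs in time according to a random Lipschitz function. The lower bound encodes truth assignments in the starting times of long sequences of jobs.

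## 1 Introduction

We study the following scheduling problem on $m$ uniformly related machines. The input consists of a set $J$ of $n$ jobs with positive sizes $p_j$, a partial order $\prec$ on $J$, and machine speeds $s_1,\ldots,s_m$. A schedule gives each job $j$ a machine $i$ and a time interval of length $p_j/s_i$. The intervals on one machine must be disjoint, and if $x\prec y$ then $y$ may start only once $x$ has ended. Let $C_i$ be the time at which machine $i$ ends its last job (zero if it has none). The problem of minimizing the makespan $\max_i C_i$ is denoted by $Q|prec|C_{\max}$.

Speeds and precedence constraints are each well understood in isolation. For independent jobs there are efficient polynomial time approximation schemes, due to Jansen [18] for the makespan and to Epstein and Levin [12] for the $\ell_p$ norm of $(C_1,\ldots,C_m)$. For equal speeds, Graham's list scheduling [14] is within a factor of 2 of the optimal makespan. Whether any constant factor is possible when the two features are combined is asked in the lists of open problems of Schuurman and Woeginger [25] and of Williamson and Shmoys [27].

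An $\mathcal R$-approximation algorithm runs in polynomial time and returns a schedule whose cost is within a factor $\mathcal R$ of the optimum. For a randomized algorithm we use the expected cost. The Exponential Time Hypothesis (ETH) implies that satisfiability of 3-CNF formulas with $N$ clauses cannot be decided in time $2^{o(N)}$ [16].

We have two main results. The first is a randomized $O(\sqrt{\log m}\,(\log\log m)^3)$-approximation algorithm for $Q|prec|C_{\max}$ (Theorem 12). The second is that ETH excludes ratio $o(\log\log m/(\log\log\log m)^2)$, and hence every constant ratio, even for series-parallel orders (Theorem 20). The lower bound extends to the $\ell_p$ norm objectives of [12] (Corollary 21). We do not close the gap between the two bounds, and we do not obtain the lower bound from $P\ne NP$ alone.

We now describe earlier work. Jaffe [17] obtained ratio $O(\sqrt m)$. Chudak and Shmoys [7] obtained $O(\log m)$, as did Chekuri and Bender [6] by a combinatorial method, and Li [23] improved this to $O(\log m/\log\log m)$. Lower bounds for identical machines apply here as well. These include $4/3$ [22], and $2-\varepsilon$ under a variant of the Unique Games Conjecture [26]. Super-constant lower bounds were known only under hypotheses introduced for this purpose. Bazzi and Norouzi-Fard [3] used a hypothesis on $k$-partite graphs. Davies et al. [9] used a conjecture on unit jobs that are each tied to one machine. Guruswami, Ren and Tang [15] recently proved inapproximability results for the latter model. To transfer such a result to related machines one needs instances with very few machines, since the reduction of [3, 9] is exponential in their number.

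**Outline.** Our relaxation defines a metric on the jobs in which every ball contains little work (Section 2). We then stretch the jobs so that their work is carried by chains of total weight $O(\log m)$, using the entropy splitting argument of [8] (Section 3). Shifting the jobs by a Lipschitz function preserves the order, and Section 4 finds a random shift after which almost all of the work sees low congestion. The chains allow us to treat all time scales at a cost that is polynomial in $\log\log m$. The factor $\sqrt{\log m}$ is paid at one scale per job. List scheduling handles the remaining jobs (Section 5). These sections borrow random delays from [21], the use of metrics for ordering and scheduling from [13, 10], and embedding ideas from [4, 20].

The lower bound is proved in Section 6. We split a formula among players who run short tests, as in [19], and we simulate resources by groups of machines, as in [3]. The new idea is that one starting time can encode many variables, so that few resources suffice. Several routine proofs are deferred to the Appendix.

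## 2 Preliminaries

Logarithms are to base 2, $z^+=\max\{z,0\}$, and $[h]=\{1,\ldots,h\}$. A *chain* is a set of pairwise comparable jobs, and an *antichain* is a set of pairwise incomparable jobs. A metric $d$ (zero distances are allowed) has *negative type* if $d(x,y)=\|v_x-v_y\|_2^2$ for some vectors $v_x$. This class contains all $\ell_1$ metrics and is closed under sums. We use the following result of Arora, Lee and Naor, whose algorithmic proof builds on [2, 5].

**Theorem 1 ([1])** *There are constants $C_0\ge1$ and $\pi_0>0$ with the following property. Given a metric $d$ of negative type on at most $N$ points, where $N\ge 2$, and given $R>0$, one can sample in polynomial time a set $A$ of points such that whenever $d(x,y)\ge R$,*
$$\Pr\left[x\in A\ \text{ and }\ d(y,A)\ge \frac{R}{C_0\sqrt{\log N}}\right]\ge\pi_0 .$$

Using only a fastest machine gives ratio $m$, so we assume that $m$ exceeds a large absolute constant. Let $k=\lceil\log m\rceil+1$ and $B=\lceil\sqrt k\rceil$.

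**Rounding the speeds.** We scale the largest speed to 1 and round all speeds down to powers of 2. This at most doubles the optimum, and schedules for the rounded speeds remain feasible for the original ones. Let OPT be the new optimum. We assume $1=s_1\ge\cdots\ge s_m$, and we put $s_{m+1}=0$, $S_i=s_1+\cdots+s_i$ and $P=\sum_jp_j$.

**The relaxation.** The variables $q_j$ and $t_j$ stand for the length and the midpoint of the interval of job $j$, and $d_0(x,y)$ stands for $|t_x-t_y|$. We minimize $T$, requiring $d_0$ to be a metric of negative type on $J$ and

$$p_x\le q_x\le T,\qquad 0\le t_x\le T,\qquad d_0(x,y)\le T\qquad\forall x,y, \tag{1}$$

$$t_y-t_x\ge\max\left\{d_0(x,y),\ \tfrac12(q_x+q_y)\right\}\qquad\forall x\prec y, \tag{2}$$

$$\sum_{y\in J}p_y\left(1-\frac{q_ys_{i+1}}{p_y}-\frac{d_0(x,y)+q_y}{r}\right)^+\le2rS_i\qquad\forall x,i,r. \tag{3}$$

In (3), $r$ ranges over the powers of 2 in $[\min_jp_j,32P]$. Given a solution, let $i(j)$ be the largest index $i$ with $p_j/s_i\le2q_j$.

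**Claim 2** *A feasible solution with $T\le2\,\mathrm{OPT}$ can be found in polynomial time. For every job $x$, index $i$ and real $r>0$, the jobs $y$ with $i(y)\le i$ and $d_0(x,y)+q_y\le r$ have total size at most $64rS_i$.*

**Grouping the machines.** A *class* is the set of all machines of one speed, excluding machine 1. A class is *useful* if it has at least $B$ machines and their speed is at least $1/m$. We scan the useful classes from fastest to slowest and collect them into nonempty *groups*. A group is closed as soon as its total speed is at least that of all earlier groups together. An unfinished last group is not used. There are at most $k$ groups, and $\sigma_g$ denotes the total speed of group $g$.

Let $J_0$ be the set of jobs with $S_{i(j)}\le8B$, and put $\sigma_0=B$. Every other job $j$ is placed in $J_g$, where $g$ is the last group contained in $\{1,\ldots,i(j)\}$.

**Claim 3** *This partition is well defined, and $S_{i(j)}\le8\sigma_g$ for $j\in J_g$. If $J\ne J_0$, then the last group has total speed at least $S_m/8$.*

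The *mass* of $j\in J_g$ is $\mu_j=p_j/\sigma_g$. Claims 2 and 3, with $r=2T$, give $\mu(J_g)=O(T)$ for every $g$. Hence $\mu(J)=O(kT)$.

## 3 Representing the instance by chains and a metric

We would like to process job $j$ at rate $\mu_j/a_j$ for $a_j$ time units, where chains are short and antichains have a small total rate.

**Lemma 4** *In polynomial time we can find numbers $a_j>0$ whose sum over any chain is at most $T$, and a family of chains $\gamma$ with weights $F_\gamma\ge0$, such that*
$$\sum_{\gamma\ni j}F_\gamma\ge\frac{\mu_j}{a_j}\quad\forall j,\qquad\text{and}\qquad 1\le W:=\sum_\gamma F_\gamma=O(k).$$

**Proof.** Let $a^*$ maximize $\sum_j\mu_j\ln a_j$ over the nonnegative vectors whose sum over every chain is at most $T$. First-order optimality gives $\sum_j\mu_j(a_j/a_j^*-1)\le0$ for every feasible $a$. For an antichain $Q$, the vector that equals $T$ on $Q$ and zero elsewhere is feasible. Therefore $\sum_{j\in Q}\mu_j/a^*_j\le\mu(J)/T$.

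Compute a feasible $a$ within additive error $\min_j\mu_j/10$ by the ellipsoid method. With $z_j=a_j/a_j^*$, the same optimality condition shows that the error is at least $\sum_j\mu_j(z_j-1-\ln z_j)$. All terms are nonnegative, so $z_j\ge1/2$ for every $j$. Thus the sum of $\mu_j/a_j$ over an antichain is at most $2\mu(J)/T=O(k)$. By the weighted form of Dilworth's theorem, the demands $\mu_j/a_j$ have a fractional cover by chains of at most this total weight, and a minimum flow computation finds it. If $W<1$, we scale the weights up. ∎

From now on, "the chains" are those of this family. Let $u_j$ be $a_j/2$ plus the largest sum of the values $a_x$ over a totally ordered set of predecessors of $j$. Define
$$\ell_j=a_j+2q_j,\qquad c_j=5t_j+2u_j,$$
$$d(x,y)=d_0(x,y)+\ell_x+\ell_y+|c_x-c_y|\quad(x\ne y),\qquad d(x,x)=0 .$$
The metric $d$ is the sum of $d_0$, a star metric and a line metric, so it has negative type. All distances and all values $\ell_j$ are $O(T)$.

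**Lemma 5** *The following properties hold.*

*(a) If $x\prec y$, then $c_y-c_x\ge d(x,y)/2$.*

*(b) For all $x$, $g$ and $r$, the jobs of $J_g\setminus\{x\}$ within distance $r$ of $x$ have mass $O(r)$.*

*(c) For $\epsilon>0$, a subset of a chain on which $c$ varies by at most $R$ can be split into at most $2R/\epsilon+1$ parts of diameter at most $\epsilon$.*

**Proof.** If $x\prec y$, then $u_y-u_x\ge(a_x+a_y)/2$. Together with (2) this gives $c_y-c_x\ge d_0(x,y)+\ell_x+\ell_y$, which is (a). Part (b) follows from Claims 2 and 3, as $d(x,y)\ge d_0(x,y)+q_y$. For (c), split the range of $c$ into intervals of length $\epsilon/2$ and apply (a). ∎

## 4 Applying random shifts

In this section we construct random functions $\varphi_1,\varphi_2:J\to\mathbb R$, each of them $\frac1{120}$-Lipschitz with respect to $d$. They define the *window* $I_j$ and the *starting point* $\theta_j$ of each job:
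$$\tau_j=c_j+\varphi_1(j)+\varphi_2(j),\qquad I_j=[\tau_j,\tau_j+\ell_j/30],\qquad\theta_j=\tau_j+U_j\ell_j/60 .$$
The variables $U_j$, and the variables $\zeta_f$ and $\xi_E$ used below, are independent and uniform on $[0,1]$. We call distinct jobs $x,y$ *concurrent* if $|c_x-c_y|\le d(x,y)/20$. Lemma 5(a) and the inequality $\ell_x+\ell_y\le d(x,y)$ give the following.

**Observation 6** *If $x\prec y$, then $I_x$ ends before $I_y$ begins. Distinct jobs whose windows meet are concurrent.*

A job $j$ is *regular* if $j\notin J_0$ and $\ell_j<mp_j$. The chains through a regular job weigh at least $\mu_j/\ell_j\ge m^{-2}$. The *congestion* of a regular job $x\in J_g$ is
$$L_x=\sum\left\{\mu_y/\ell_y\ :\ y\in J_g\setminus\{x\}\text{ is regular and }\theta_x\in I_y\right\}.$$
The jobs in this sum form an antichain. Thus, by Lemma 4,

$$\text{the jobs of a set }Q\text{ contribute to }L_x\text{ at most the weight of the chains meeting }Q. \tag{4}$$

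Let $\nu(x,r)$ be the weight of the chains that contain a job within distance $r$ of $x$. Let $\rho(x)$ be the least $r\ge0$ with $\nu(x,r)\ge1$. The function $\rho$ is 1-Lipschitz. A pair of distinct jobs is *near* if $d(x,y)\le8\min\{\rho(x),\rho(y)\}$, and it is *far* if it is concurrent and not near. Accordingly we write $L_x=L_x^{\rm near}+L_x^{\rm far}$.

**Far pairs.** The next lemma explains why the number of time scales does not affect the ratio.

**Lemma 7** *If $(x,y)$ is far, then no chain is within distance $d(x,y)/7$ of both jobs. Moreover, the sum of $\mu_x\mu_y/d(x,y)$ over the far pairs that lie in a common set $J_g$ is $O(\log k)\,\mu(J)$.*

**Proof.** Write $d=d(x,y)$. If jobs $u,v$ of one chain were within $d/7$ of $x,y$ respectively, Lemma 5(a) would give $5d/7\le d(u,v)\le2|c_u-c_v|\le4d/7+d/10$, which is false.

Charge the pair to a job with the smaller value of $\nu(\cdot,d/8)$, say $x$. The pair is not near, so $\nu(y,d/8)\ge1$. If $2^{b-1}<d\le2^b$, then the first part gives
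$$\nu(x,2^{b+1})\ge\nu(x,d/8)+\nu(y,d/8)\ge\max\{1,\,2\nu(x,2^{b-4})\}.$$
Since $\nu\le W$, for a fixed $x$ at most $\log W+1$ integers $b$ in each residue class modulo 5 satisfy this inequality. By Lemma 5(b), the pairs charged to $x$ with one value of $b$ contribute $O(\mu_x)$. ∎

For each $b=0,\ldots,\lfloor\log W\rfloor$ we perform $\Theta(\log k)$ independent trials. A trial selects each chain $\gamma$ independently with probability $1-\exp(-F_\gamma/2^b)$. It outputs the function $f$ which is the distance to the union of the selected chains, or $f=0$ if none is selected. We obtain $H=O(\log^2k)$ functions, all 1-Lipschitz, and we set
$$\varphi_1=\frac1{120H}\sum_f\zeta_f\,f .$$

**Lemma 8** *We have $\sum_{x\text{ regular}}\mu_x\,\mathbb E[L_x^{\rm far}]=O(\log^4k)\,\mu(J)$.*

**Proof.** Let $\beta=56(\lfloor\log W\rfloor+1)$, and consider a far pair $(x,y)$ at distance $d$. For $r\in[d/8,d/7]$, the value $\nu^*(r)=\max\{\nu(x,r),\nu(y,r)\}$ lies in $[1,W]$. Hence this interval contains radii $r$ and $r'=r+d/\beta$ with $\nu^*(r')\le2\nu^*(r)$. By symmetry assume $\nu^*(r)=\nu(x,r)$, and let $2^b\le\nu(x,r)<2^{b+1}$.

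A trial with this $b$ selects a chain within $r$ of $x$ with probability at least $1-1/e$. It selects no chain within $r'$ of $y$ with probability at least $e^{-4}$. These events are independent by Lemma 7. With a suitable constant in the number of trials, we conclude that with probability at least $1-k^{-2}$ some $f$ satisfies $|f(x)-f(y)|\ge d/\beta$.

Now fix $x$. A job $y$ far from $x$ is *separated* if some $f$ satisfies $|f(x)-f(y)|\ge d(x,y)/(2\beta)$. Consider the jobs of one chain that are far from $x$, and let $R$ be their largest distance from $x$. On these jobs $c$ varies by at most $R/10$. They therefore have diameter at most $R/5$, and all are at distance at least $4R/5$ from $x$. Split them into $O(\beta)$ parts of diameter at most $R/(4\beta)$, and apply the previous paragraph to one job of each part. With probability $1-O(\beta k^{-2})$, all these jobs are separated. By (4), the jobs that are not separated contribute $O(W\beta k^{-2})=O(1)$ to $\mathbb E[L^{\rm far}_x]$.

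If $f$ separates $y$, condition on everything except $\zeta_f$. Then $\theta_x-\tau_y$ is an affine function of $\zeta_f$ whose slope has absolute value at least $d(x,y)/(240H\beta)$. Hence $\theta_x\in I_y$ with probability at most $8H\beta\ell_y/d(x,y)$, and the expected contribution of $y$ is at most $8H\beta\mu_y/d(x,y)$. Lemma 7 completes the proof. ∎

**Near pairs.** Let $x$ be a regular job with $\rho(x)>0$; a job with $\rho(x)=0$ is in no near pair. Let $r$ be the power of 2 with $r\le\rho(x)<2r$, and let $z=\lfloor c_x/r\rfloor$. The *box* of $x$ is
$$V=V_{r,z}=\{y\text{ regular}:\ r/9\le\rho(y)\le18r,\ \ |c_y-zr|\le17r\}.$$
As $\rho$ and $c$ are 1-Lipschitz, $V$ contains $x$ and every regular job near $x$. We perform the following construction independently for each of the at most $n$ pairs $(r,z)$ that arise.

Let $Z$ be a maximal subset of $V$ whose pairwise distances exceed $r/m$. By Lemma 5(c), a chain contains $O(m)$ jobs of $Z$. The chains through each of these jobs weigh at least $m^{-2}$, so $|Z|=O(Wm^3)$, which is at most $m^4$. Put $\alpha=100C_0\sqrt{\log m}$ and $\Delta=r/\alpha$. Apply Theorem 1 to $Z$ with $R=r/10$, and draw $h=\Theta(\log k)$ independent sets $A_1,\ldots,A_h$. The separation guaranteed by the theorem is at least $5\Delta$. For every job $y$ and every $u\in(0,1)$, let
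$$\psi_i(y)=\min\left\{1,\left(d(y,A_i)/\Delta-2\right)^+\right\},\qquad E(y,u)=\{i\in[h]:\psi_i(y)>u\},$$
where $d(y,\emptyset)=\infty$. Using one variable $\xi_E$ for each $E\subseteq[h]$, define
$$b_V(y)=\Delta\int_0^1\xi_{E(y,u)}\,du,\qquad\varphi_V(y)=\min\left\{b_V(y),\ (r/18-d(y,V))^+\right\}.$$

The sets $E(y,u)$ and $E(y',u)$ differ on a set of values $u$ of measure at most $h\,d(y,y')/\Delta$. Thus $b_V$ and $\varphi_V$ are $h$-Lipschitz. They coincide on $V$, since $b_V\le\Delta\le r/18$. If $\varphi_V(y)\ne0$, then $r/18<\rho(y)<19r$ and $|c_y-zr|<18r$, and for a given $y$ this holds for $O(1)$ boxes. Consequently
$$\varphi_2=\frac1{C_1h}\sum_V\varphi_V$$
is $\frac1{120}$-Lipschitz for a sufficiently large constant $C_1$.

For a fixed $y$ the sets $E(y,u)$ are nested, so at most one set of each cardinality occurs. One of them occurs for a set of values $u$ of measure at least $1/(h+1)$. We fix such a set, as a function of $A_1,\ldots,A_h$ only, and call it the *label* of $y$ in $V$.

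**Lemma 9** *Fix a box $V$. With probability $1-O(1/k)$ over $A_1,\ldots,A_h$, for every $E$ the chains that contain a job of $V$ with label $E$ weigh at most 2.*

**Proof.** Call an ordered pair of chains $(\gamma,\gamma')$ *faulty* if there are $y\in\gamma\cap V$ and $y'\in\gamma'\cap V$ with equal labels and $d(y,y')\ge r/9$.

Split each of $\gamma\cap V$ and $\gamma'\cap V$ into $O(\alpha)$ parts of diameter at most $\Delta$. Since $r/m\le\Delta$, each part lies within $2\Delta$ of some point of $Z$, which we associate with it. If $d(y,y')\ge r/9$, the associated points are at distance at least $r/9-4\Delta\ge r/10$. If the event of Theorem 1 holds for these points and some $A_i$, then $\psi_i(y)=0$ and $\psi_i(y')=1$, so the labels differ. A pair is therefore faulty with probability $O(\alpha^2)(1-\pi_0)^h$, which is at most $k^{-3}$ for a suitable $h$. By Markov's inequality, with probability $1-O(1/k)$ the sum of $F_\gamma F_{\gamma'}$ over the faulty pairs is at most 1.

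Assume this holds, and let $M$ be the weight in the statement. In each chain $\gamma$ counted in $M$, choose a job $y_\gamma\in V$ with label $E$. For a fixed $\gamma$, the chains $\gamma'$ with $d(y_\gamma,y_{\gamma'})<r/9$ weigh less than 1, because $\rho(y_\gamma)\ge r/9$. All other pairs are faulty. Hence $M^2\le M+1$, and $M\le2$. ∎

**Lemma 10** *There is a value $\Lambda=\Theta(\sqrt k\log^3k)$ such that every regular job $x$ satisfies $\Pr[L_x^{\rm near}>\Lambda/480]=O(1/\sqrt k)$.*

**Proof.** We may assume $\rho(x)>0$. Let $V$ be the box of $x$, and fix sets $A_i$ for which the conclusion of Lemma 9 holds. Let $Y_E$ be the contribution to $L_x^{\rm near}$ of the jobs with label $E$. By (4), $0\le Y_E\le2$.

Fix a cardinality $v\in\{0,\ldots,h\}$. Condition on all random variables except those $\xi_E$ of this box for which $|E|=v$ and $E$ is not one of the sets $E(x,u)$. This determines $\theta_x$. If $y\in V$ has a label $E$ of cardinality $v$, then no other set of this cardinality occurs in $b_V(y)$. Thus the variables $Y_E$ with $|E|=v$ are conditionally independent.

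For all but at most one of these sets $E$, the variable $\xi_E$ is still free. For a job $y$ with such a label, $\tau_y$ is affine in $\xi_E$ with slope $\Omega(\Delta/h^2)$, so $\theta_x\in I_y$ with probability $O(h^2\ell_y/\Delta)$. The jobs near $x$ are within distance $16r$ of it. By Lemma 5(b), the conditional expectation of $\sum_{|E|=v}Y_E$ is at most $2+O(h^2r/\Delta)$, which is at most some $M_0=\Theta(h^2\alpha)$.

The conditional variance is at most $2M_0$, so the sum exceeds $2M_0$ with probability at most $2/M_0$. A union bound over $v$ proves the lemma with $\Lambda=960(h+1)M_0$. ∎

## 5 List scheduling to complete the solution

Each regular job $j\in J_g$ independently picks a class of group $g$, with probability proportional to the total speed of the class. If the machines of this class have speed $s$, the *planned interval* of $j$ is $[\Lambda\theta_j,\Lambda\theta_j+p_j/s)$. Since $p_j/s\le2q_j\le\ell_j$ and $\Lambda\ge60$, this interval is contained in $\Lambda I_j$.

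A job $x$ that picked a class with $m'$ machines is *blocked* if $\Lambda\theta_x$ lies in the planned intervals of at least $\lfloor m'/2\rfloor$ other jobs that picked this class. The other regular jobs are *accepted*.

**Lemma 11** *The expected mass of the blocked jobs is $O(\sqrt k\log k)\,T$.*

**Proof.** Fix a regular $x\in J_g$. Condition on $\varphi_1,\varphi_2,U_x$ and on the class of $x$, which has $m'\ge B$ machines of speed $s$. The other regular jobs $y\in J_g$ are counted against $x$ independently. Job $y$ can be counted only if $\theta_x\in I_y$, and then with probability at most
$$\frac{m's}{\sigma_g}\cdot\frac{p_y/s}{\Lambda\ell_y/60}=\frac{60m'}{\Lambda}\cdot\frac{\mu_y}{\ell_y}.$$
If $L_x\le\Lambda/240$, the count has mean and variance at most $m'/4$, so $x$ is blocked with probability $O(1/B)$. Otherwise $L_x^{\rm near}$ or $L_x^{\rm far}$ exceeds $\Lambda/480$. By Lemma 10, and by Lemma 8 with Markov's inequality, the expected blocked mass is
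$$O\left(\frac1B+\frac1{\sqrt k}+\frac{\log^4k}{\Lambda}\right)\mu(J)=O(\sqrt k\log k)\,T.\qquad∎$$

In a class with $m'$ machines, no point lies in more than $\lfloor m'/2\rfloor$ planned intervals of accepted jobs, since otherwise the last of them to start would be blocked. We can therefore assign these jobs to $\lfloor m'/2\rfloor$ machines of the class without overlaps. We add the resulting order on each machine to the precedence constraints.

The remaining machines of group $g$ form a *pool* of total speed at least $\sigma_g/2$, and machine 1 forms a pool of its own. A blocked job is sent to the pool of its group, and the jobs of $J_0$ are sent to machine 1. The other non-regular jobs have $\ell_j\ge mp_j$, and they are sent to the pool of the last group. In every case, job $j$ takes at most $\ell_j$ time on each machine of its pool.

We now run list scheduling. An accepted job starts as soon as its predecessors have ended. Any other job starts as soon as its predecessors have ended and a machine of its pool is idle.

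For the analysis, associate with each job that was not accepted the interval $[\Lambda\theta_j,\Lambda\theta_j+\ell_j)\subseteq\Lambda I_j$, and with each accepted job its planned interval. Every precedence constraint, old or new, leads from an interval to a later disjoint one. All intervals lie in a range of length $O(\Lambda T)$. Thus the constraints are acyclic, and the total processing time along any path of constraints is $O(\Lambda T)$.

Start from the job that ends last, and move repeatedly to the predecessor that ends last. At every moment of the schedule, either a job of this path is running, or one is waiting while all machines of its pool are busy. A pool is fully busy for at most its total work divided by its total speed. Summed over the pools, the jobs of $J_0$ contribute $B\mu(J_0)=O(BT)$, and the blocked jobs contribute at most twice their mass. By Claim 3, the other non-regular jobs contribute at most $16P/S_m\le16\,\mathrm{OPT}$. By Lemma 11 the expected makespan is $O(\Lambda)\,\mathrm{OPT}$, which proves our first result.

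**Theorem 12** *The problem $Q|prec|C_{\max}$ has a randomized $O(\sqrt{\log m}\,(\log\log m)^3)$-approximation algorithm.*

## 6 Ruling out a constant approximation ratio

The notation of this section is independent of that of Sections 2–5. We start from Dinur's quasi-linear PCP theorem, combined with the standard reduction to bounded occurrences.

**Theorem 13 ([11, 24])** *There are constants $c,\Delta$ and $0<\delta<1/2$, and a polynomial time algorithm that maps a 3-CNF formula with $N$ clauses to a 3-CNF formula $\Phi$ with $M=O(N\log^cN)$ clauses, in which every variable occurs at most $\Delta$ times. If the input is satisfiable, so is $\Phi$. Otherwise every assignment violates at least $2\delta M$ clauses of $\Phi$.*

We refer to these as the *yes* case and the *no* case. For large $N$ and a small constant $\kappa>0$, put
$$K=\left\lfloor\frac{\kappa\log N}{(\log\log N)^2}\right\rfloor,\quad r=\lceil\log^{c+3}N\rceil,\quad\ell=\left\lceil\frac{12\ln K}\delta\right\rceil,\quad w=(2r)^\ell,\quad\varepsilon=\frac1{8w\ell}.$$
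We may assume that $r$ divides $M$. To ensure this, take disjoint copies of $\Phi$ until $M\ge N$, add fewer than $r$ clauses on new variables, and halve $\delta$.

**Players.** Split the clauses into $r$ lists of equal length, and let $X_a$ be the set of variables of list $a$. With $D=3\Delta M/r$, greedy coloring gives a map $\pi$ from the variables to $[D]$ that is injective on each $X_a$.

There are $2r$ *players*. Player $a\le r$ owns list $a$, and the other $r$ players are *clocks*. A *state* is a pair $(a,\lambda)$ of a player and a vector $\lambda\in\{0,1,2\}^D$. A state $(a,\lambda)$ of an owner and a state $(b,\theta)$ of a clock together define an assignment to $X_a$, in which $x$ is true exactly when $\lambda_{\pi(x)}\ne\theta_{\pi(x)}$.

Let $I_{ab}=[D]$ if $a=b$ or if both players are clocks. Let $I_{ab}=\pi(X_a\cap X_b)$ for distinct owners, and let $I_{ab}=\emptyset$ otherwise. States of players $a$ and $b$ *clash* in either of the following situations:

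1. Their vectors differ in a coordinate of $I_{ab}$.
2. One player is an owner, the other is a clock, and the assignment they define violates at least a $\delta$ fraction of the owner's list.

**Claim 14** *In the no case, a set of states without clashes omits at least $\delta r$ players.*

**Proof.** This is clear if the set has no clock. Otherwise its clocks share one vector, each owner has at most one state, and the resulting assignments agree on common variables. Extend them to an assignment of $\Phi$. It violates at most $\delta M$ clauses in the lists of the owners that are present. It therefore violates at least $\delta M$ clauses in the other lists, so there are at least $\delta r$ such lists. ∎

**Tests.** Let $q$ be a prime in $[D/\varepsilon,2D/\varepsilon]$, and let $t=\lceil\ln(1/\varepsilon)/\delta\rceil$. A *test* is an element $\omega=(z,e_1,\ldots,e_t)$ of $\Omega=\mathbb Z_q\times[M/r]^t$. Under a test, a state writes bits into some one-bit *registers* and leaves the others untouched, as follows.

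1. Each unordered pair of players $\{a,b\}$, including $a=b$, has $\lceil\log q\rceil$ registers. A state of $a$ or of $b$ with vector $\lambda$ writes into them the number $\sum_{i\in I_{ab}}\lambda_iz^i\bmod q$.
2. There is a register $(a,v,u)$ for each owner $a$, each $v\in[t]$ and each $u\in\{0,1,2\}^3$. We view $u$ as a possible restriction of a clock's vector to the coordinates of the variables of clause $e_v$ in list $a$. A state of a clock writes 1 if $u$ is its restriction. A state of $a$ writes 0 if, together with $u$, it defines values that violate this clause.

A test *exposes* a clash of the first kind if the two numbers written for $\{a,b\}$ differ. It exposes a clash of the second kind if one of the clauses $e_1,\ldots,e_t$ of the owner's list is violated. In both cases the two states write different bits into some register.

**Claim 15** *Every clash is exposed by all but at most an $\varepsilon$ fraction of the tests.*

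**Proof.** A nonzero polynomial of degree at most $D$ over $\mathbb Z_q$ has at most $D\le\varepsilon q$ roots, and $(1-\delta)^t\le\varepsilon$. ∎

**Threads and steps.** Index the first $\ell D$ primes as $P_{j,i}$, for $j\in[\ell]$ and $i\in[D]$, and let $Y$ be their product. For an integer $y$, define $\lambda^j(y)\in\{0,1,2\}^D$ as follows. Its coordinate $i$ is 2 if $P_{j,i}$ divides $y$, and otherwise it is the parity of the remainder $y\bmod P_{j,i}$. The vectors $\lambda^j(y)$ and $\lambda^j(y+1)$ differ in every coordinate.

There are $w$ *threads*, one for each $A=(a_1,\ldots,a_\ell)\in[2r]^\ell$. Thread $A$ is a sequence of *blocks* $y=0,\ldots,Y-1$. The state of block $y$ at *level* $j$ is $(a_j,\lambda^j(y))$. The block consists of the *steps* $(A,y,\omega)$ for all $\omega\in\Omega$, in one fixed order of $\Omega$. Each thread thus has $L=Y|\Omega|$ steps.

We take one copy of the registers for each level, and $\lceil\log|\Omega|\rceil$ further registers. Let $R$ be the total number of registers. Step $(A,y,\omega)$ writes the index of $\omega$ into the further registers. Into copy $j$ it writes what its state at level $j$ writes under $\omega$.

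A *tree* is a rooted binary tree in which each internal node is marked by a register and has a 0-child and a 1-child, and each leaf is marked by a thread. A step *reaches* a leaf if the leaf is marked by its thread and, at every internal node on the path to the leaf, the step writes into that node's register the bit of the child taken.

A set of steps of distinct threads is *separable* if it is in bijection with the leaves of a tree so that each step reaches its leaf. Single steps are separable, and pruning shows that nonempty subsets of separable sets are separable. Let $\mathrm{sep}(U)$ be the largest size of a separable subset of $U$, with $\mathrm{sep}(\emptyset)=0$.

Suppose that $U_1,U_2,\ldots\subseteq U$, that all steps of $U_i$ write the same word into a common list of registers, and that these words are distinct. Branching on the registers and attaching a tree for each $U_i$ gives

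$$\mathrm{sep}(U)\ge\sum_i\mathrm{sep}(U_i). \tag{5}$$

**Lemma 16** *Consider the no case. Let $U$ be a set of steps of distinct threads. Suppose that whenever two of them have the same test, this test exposes every clash between their states at a common level. Then $|U|\le\mathrm{sep}(U)^2\,w/K^3$.*

**Proof.** Assume first that all steps have the same test. We show by downward induction on $j$ that if the threads of $U$ agree in their first $j$ players, then
$$|U|\le\mathrm{sep}(U)^2\left(2r(1-\delta/4)\right)^{\ell-j}.$$
For $j=\ell$ there is at most one step, and the bound holds. For $j<\ell$, partition $U$ into sets $U_{a,\lambda}$ by the state at level $j+1$. Put $n_0=\mathrm{sep}(U)$ and $n_{a,\lambda}=\mathrm{sep}(U_{a,\lambda})$.

Distinct states of player $a$ clash, so those that occur write distinct words into the registers of $\{a,a\}$. By (5), $\sum_\lambda n_{a,\lambda}\le n_0$ for every $a$. Applying (5) to a single register shows that two states with $n_{a,\lambda}>n_0/2$ cannot clash. By Claim 14, at least $\delta r$ players have no such state, and for these players $\sum_\lambda n_{a,\lambda}^2\le n_0^2/2$. Therefore
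$$\sum_{a,\lambda}n_{a,\lambda}^2\le(2r-\delta r/2)\,n_0^2=2r(1-\delta/4)\,n_0^2 .$$
Summing the induction hypothesis over the sets $U_{a,\lambda}$ completes the induction. The case $j=0$ gives the lemma for a common test, since $(1-\delta/4)^\ell\le K^{-3}$.

In general, partition $U$ into sets $U_\omega$ by the test. By (5), $\sum_\omega\mathrm{sep}(U_\omega)^2\le\mathrm{sep}(U)^2$, and the lemma follows. ∎

**The scheduling instance.** Number the trees with at most $K$ leaves by $1,\ldots,k$. A step *uses* a tree if it reaches one of its leaves. Every step uses a tree with a single leaf.

Fix an integer constant $\eta\ge2$; the value 2 suffices for the makespan. For tree $i$ we create $m_i=K^{\eta(k-i)}$ machines of speed $K^i$. For each step and each tree $i$ that it uses, we create $m_i$ jobs of size $K^i$. All jobs of a step precede all jobs of the later steps of its thread, and there are no other constraints. This order is series-parallel. Summing a geometric series shows that

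$$\text{the machines of speed at least }K^i\text{ have total speed at most }2m_iK^i. \tag{6}$$

**Lemma 17** *In the yes case there is a schedule of makespan at most $2L$.*

**Proof.** Fix a satisfying assignment. For each thread $A$, use the Chinese remainder theorem to choose an integer $o_A\in[0,Y)$ as follows. Its residue modulo $P_{j,i}$ is 1 if $a_j$ is an owner and $i=\pi(x)$ for a true variable $x\in X_{a_j}$. All its other residues are 0.

Divide time into $2Y$ phases of length $|\Omega|$. Thread $A$ runs block $y$ in phase $y-o_A+Y$, one step per time unit, and the jobs for tree $i$ run on the machines of tree $i$. It remains to show that simultaneous steps never use the same tree.

In phase $y_0+Y$, each active thread $A$ runs block $y_0+o_A$. At level $j$, every clock has the vector $\lambda^j(y_0)$. An owner has the same vector, except that the coordinates of its true variables are taken from $\lambda^j(y_0+1)$. Hence the vectors of any two players $a,b$ agree on $I_{ab}$, and every owner defines with every clock a restriction of the satisfying assignment. Simultaneous steps also have the same test. They therefore never write different bits into one register.

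Two steps of distinct threads that use one tree reach distinct leaves. They would write different bits into the register at the lowest common ancestor of these leaves, so they cannot be simultaneous. ∎

**Lemma 18** *In the no case every schedule has makespan greater than $gL$, where $g=K/17$.*

**Proof.** Consider a schedule of makespan at most $gL$. The *period* of a step is the interval $(f',f]$, where $f$ is the time at which its last job ends, and $f'$ is this time for the previous step of the thread (or zero). The period of a block is the union of the periods of its steps. Every period has length at least $1/2$. Indeed, let the step use tree $i$. Either one of the corresponding jobs runs at a speed below $K^i$, which takes at least $K$ time units, or (6) applies.

Call a step *long* if its period has length more than $4g$. A thread has at most $L/4$ long steps.

Call $(A,y,\omega)$ *spoiled* if the period of its block meets that of a block of another thread, and at some level the states of the two blocks have a clash that $\omega$ does not expose. For two fixed threads, at most $2Y$ pairs of blocks have intersecting periods. By Claim 15, a thread has at most $w\cdot2Y\cdot\ell\cdot\varepsilon|\Omega|=L/4$ spoiled steps.

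At least $wL/2$ steps are neither long nor spoiled, and their periods have total length at least $wL/4$. Hence some time $\tau$ lies in the periods of a set $U$ of at least $w/(4g)\ge w/K$ such steps. They belong to distinct threads, and $U$ satisfies the hypothesis of Lemma 16. Thus $\mathrm{sep}(U)\ge K$, and $K$ steps of $U$ use a common tree $i$.

The corresponding jobs have total size $K\cdot m_iK^i$, and they all run during $[\tau-4g,\tau+4g]$. None runs at a speed below $K^i$, as it would take at least $K>4g$ time units. Now (6) gives $K\le16g$, a contradiction. ∎

**Claim 19** *For sufficiently small $\kappa$, the instance can be constructed in time $2^{o(N)}$, and $\log\log m\le\log N$.*

An algorithm with ratio at most $K/34$ on these instances distinguishes the two cases, and so decides satisfiability in time $2^{o(N)}$. The number $m$ tends to infinity with $N$, and $x/\log^2x$ is increasing for large $x$. Hence $K=\Omega(\log\log m/(\log\log\log m)^2)$, and our second result follows.

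**Theorem 20** *There is a constant $\kappa'>0$ such that, assuming ETH, no polynomial time algorithm for $Q|prec|C_{\max}$ has ratio at most $\kappa'\log\log m/(\log\log\log m)^2$ for all large $m$, even for series-parallel orders. In particular, the problem has no constant factor approximation algorithm.*

**Corollary 21** *Assume ETH and fix $p>1$. Minimizing the $\ell_p$ norm of $(C_1,\ldots,C_m)$ on uniformly related machines with precedence constraints has no constant factor approximation algorithm.*

Under the randomized version of ETH, the same proofs exclude randomized algorithms.

# A Omitted proofs

## A.1 Proof of Claim 2

Give the variables their intended values in an optimal schedule. Then $d_0$ is a line metric, and (1) and (2) hold with $T=\mathrm{OPT}$. If the term of $y$ in (3) is positive, then $y$ runs on a machine faster than $s_{i+1}$, and its interval lies in $[t_x-r,t_x+r]$. Such jobs have total size at most $2rS_i$, so (3) holds.

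The relaxation can be written as a semidefinite program of polynomial size. It has a strictly feasible point of polynomial encoding length: take all $q_j>32P$, a uniform metric, widely spaced times $t_j$ in a linear extension of $\prec$, and a large $T$. The ellipsoid method therefore finds a feasible solution with $T\le2\,\mathrm{OPT}\le2P$.

For the second assertion we may assume $\min_jp_j\le r\le2T$, since the set of jobs is empty for smaller $r$ and does not change for larger $r$. Apply (3) with the power of 2 in $[4r,8r)$. Each job $y$ in question has $q_ys_{i+1}/p_y<1/2$, so its term is at least $p_y/4$. The right hand side is at most $16rS_i$, and the claim follows.

## A.2 Proof of Claim 3

The machines outside useful classes have total speed at most $1+1+2B\le4B$. The three terms account for machine 1, the machines slower than $1/m$, and the classes with fewer than $B$ machines.

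Let $i$ be $i(j)$ or $m$, and assume $S_i>8B$. The set $\{2,\ldots,i\}$ is a union of classes, and its useful classes have total speed more than $S_i/2$. The first useful class is a group by itself, so there is a last group $g$ contained in this set. The first $g$ groups have total speed at most $2\sigma_g$. The remaining useful classes of the set have smaller total speed than these groups, as they did not close a group. Thus $S_i/2\le4\sigma_g$. For $j\in J_0$ the inequality holds by definition.

## A.3 Proof of Claim 19

We have $\ell=O(\log\log N)$, $\log w=O((\log\log N)^2)$ and $D=O(N/\log^3N)$, with constants independent of $\kappa\le1$. Hence $\log Y=O(\ell D\log N)=o(N)$, and both $\log|\Omega|$ and $R$ are polylogarithmic in $N$.

A tree with at most $K$ leaves is determined by the list of its at most $2K-1$ marks in preorder. Therefore $k\le(R+w)^{2K}$, which is at most $\sqrt N$ for small $\kappa$. It follows that $m\le2K^{\eta k}$ satisfies $\log m=O(\sqrt N\log\log N)$, which is at most $N$. There are at most $wLm=2^{o(N)}$ jobs, and direct enumeration of the steps and trees constructs the instance in time $2^{o(N)}$.

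## A.4 Proof of Corollary 21

Let $p'=p/(p-1)$ and take $\eta=\lceil p'\rceil+1$. Add $m_1$ jobs of size $KL$, each preceded by all the original jobs. In the yes case the slowest machines process the new jobs in $L$ further time units. Since $m\le2m_1$, the norm is at most $6Lm_1^{1/p}$.

In the no case, the new jobs start after time $gL$ by Lemma 18. Suppose that at least half of them run on the slowest machines. The machines they use have $C_i>gL$, and the completion times of these machines sum to at least $m_1L/2$. Hence $\sum_iC_i^p\ge(gL)^{p-1}m_1L/2$.

Otherwise, at least half of the new jobs run on faster machines. The $p'$-th powers of the speeds of all faster machines sum to at most $2m_1K^{p'-1}$, so Hölder's inequality gives
$$m_1KL/2\le\left(2m_1K^{p'-1}\right)^{1/p'}\Big(\sum_iC_i^p\Big)^{1/p}.$$

In both situations the norm is $\Omega(K^{1/p'})\,Lm_1^{1/p}$. The gap between the yes case and the no case tends to infinity, and the instance still has size $2^{o(N)}$.
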